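# The minimal spanning forest and slightly supercritical percolation above six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider nearest-neighbour percolation on $\mathbb Z^d$ for $d\ge 11$, and sufficiently spread-out percolation for every $d>6$. We prove that every tree of the minimal spanning forest has dimension six and that $R^{d-6+o(1)}$ trees meet a box of radius $R$, as predicted by Jackson and Read. Invasion clusters have dimension four, and paths to infinity have dimension two. We also prove that at $p=p_c+\varepsilon$ the $k$-th truncated moment of the cluster size has order $\varepsilon^{1-2k}$. This establishes the supercritical exponents $\gamma'=1$ and $\Delta'=2$.

## 1. Introduction

Mester [Me] constructed an invariant process that splits a slab into infinitely many robust clusters. He contrasted it with two canonical processes, Bernoulli percolation and the minimal spanning forest, which behave on slabs as they do in the plane. This leads to the question of when and how a canonical process splits a lattice. We answer it for the minimal spanning forest in the mean-field regime. The trees are not robust, so we do not address Mester's specific question about slabs.

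### Setting

Join $x,y\in\mathbb Z^d$ when $1\le\|x-y\|_1\le\rho$, and let $D$ be the degree. Write $|x|=\|x\|_\infty$, $\langle x\rangle=\max(1,|x|)$, $B_r(z)=\{x:|x-z|\le r\}$ and $B_r=B_r(0)$.

Give the edges independent uniform labels $U_e\in[0,1]$. An edge is *$p$-open* if $U_e\le p$. Let $K_p(x)$ be the $p$-open cluster of $x$, and put
$$K_p=K_p(0),\qquad \theta(p)=\mathbb P(|K_p|=\infty),\qquad \tau_p(x)=\mathbb P(x\in K_p),\qquad \tau=\tau_{p_c}.$$
Throughout we assume
$$d>6\quad\text{and}\quad \tau(x)\asymp\langle x\rangle^{2-d}.\tag{T}$$
This holds for $\rho=1$ and $d\ge11$, and for each $d>6$ when $\rho$ is large [HHS, Ha, FH].

The *minimal spanning forest* is obtained by deleting every edge whose label is the largest on some cycle. Its trees are infinite and one-ended [Al, LPS]. Let $\mathcal T(x)$ be the tree containing $x$, and $\Gamma(x)$ its path from $x$ to infinity. Let $\mathcal N_R$ be the number of trees meeting $B_R$.

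The *invasion* from $x$ starts with $x_1=x$. Given $I_n=\{x_1,\dots,x_n\}$, let $e_n$ be the edge of least label with exactly one endpoint in $I_n$. Call its label $u_n$ and its other endpoint $x_{n+1}$. Put $I(x)=\bigcup_n I_n$. The starting point is $0$ unless stated otherwise.

### Previous results

The forest is connected on $\mathbb Z^2$ [CCN] and on slabs [NTW]. Newman and Stein [NS] related its trees to the ground states of a highly disordered spin glass, and predicted that the transition to infinitely many trees occurs at dimension eight. Jackson and Read [JR] argued instead for dimension six. They predicted six-dimensional trees and $\mathcal N_R\approx R^{d-6}$ for $d>6$. Van der Hofstad and Járai [HJ] gave a heuristic for $\mathbb P(x\in I(0))\approx|x|^{4-d}$.

A recent preprint [MSF] shows that the forest is disconnected in high dimensions, and I claim no priority for that statement. I have seen only an excerpt of that preprint, so I cannot compare its exact hypotheses or estimates with those below. Nothing from it is used.

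For fixed $p>p_c$, the tail of a finite cluster was determined by Kesten and Zhang [KZ]. Hutchcroft [Hu1] found the sharp behaviour as $p\downarrow p_c$ on nonamenable graphs satisfying the $L^2$ boundedness condition. On high-dimensional lattices, Gu, Hutchcroft and Li [GHL] recently found the near-critical diffusivity and time constant. They note that the sharp theory of large finite clusters remains open.

### New results

**Theorem A.** For every $\delta>0$ there is $C$ such that, for all $x$,
$$\mathbb P(x\in\Gamma(0))\le C\langle x\rangle^{2-d+\delta},\quad \mathbb P(x\in I(0))\le C\langle x\rangle^{4-d+\delta},\quad \mathbb P(x\in\mathcal T(0))\le C\langle x\rangle^{6-d+\delta}.$$
These exponents are sharp: almost surely, for every $x$, as $R\to\infty$,
$$|\Gamma(x)\cap B_R|=R^{2+o(1)},\qquad |I(x)\cap B_R|=R^{4+o(1)},\qquad |\mathcal T(x)\cap B_R|=R^{6+o(1)}.$$
Moreover, $\mathcal N_R=R^{d-6+o(1)}$ almost surely.

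In particular, the spread-out forest has infinitely many trees already in dimension seven. By [NS], the ground states of the highly disordered spin glass have $2^{R^{d-6+o(1)}}$ distinct restrictions to $B_R$.

**Theorem B.** There are $c,C>0$, and constants $C_k$ for $k\geq1$, such that for all $p=p_c+\varepsilon\in(p_c,1)$ and $n\ge1$,
$$\mathbb P(n\le|K_p|<\infty)\le Cn^{-1/2}e^{-c\varepsilon^2n}+C_kn^{-k}.$$
For every integer $k\ge1$, as $\varepsilon\downarrow0$,
$$\mathbb E\big[|K_p|^k;\,|K_p|<\infty\big]\asymp\varepsilon^{1-2k}.$$

Some additive error is necessary, since for fixed $p$ the tail is only stretched exponential.

A quantity is *negligible in $n$* if it is $O(n^{-k})$ for every $k$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Both theorems rest on the following result.

**Theorem C.** Let $\delta>0$.

1. W.o.p. in $n$, we have $u_m\le p_c+m^{-1/2+\delta}$ for all $m\ge n$.
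2. W.o.p. in $n$, we have $I_n\subset B_{n^{1/4+\delta}}$.
3. Almost surely, $\sup_{m\ge n}u_m-p_c=n^{-1/2+o(1)}$.

### Method

A sparse set of $n$ vertices has about $\sqrt n$ contacts with critical clusters of size $n$. It is therefore unlikely that all its boundary labels are much larger than $p_c+n^{-1/2}$. Conversely, an invasion that uses only low labels consists largely of big critical clusters, and so is sparse. These two facts give an induction over scales that needs no estimate on the supercritical two-point function.

The use of contacts to rule out large finite clusters comes from [Hu2, DERST]. Those papers count contacts with the infinite cluster, whereas we count contacts with critical clusters. Section 5 uses the local regularity argument of Kozma and Nachmias [KN].

## 2. Preliminaries

Constants may depend on $d$, $\rho$ and the fixed small exponents. Scales are assumed large where needed. *Dyadic* means a power of two.

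### Percolation estimates

We use the BK inequality and the tree-graph decomposition of [AN]. We also use the following consequences of (T):
$$\mathbb P(|K_{p_c}|\ge n)\asymp n^{-1/2},\tag{1}$$
$$\mathbb P(|K_{p_c+\varepsilon}|\ge n)\le C(n^{-1/2}+\varepsilon),\qquad \theta(p_c+\varepsilon)\le C\varepsilon,\tag{2}$$
$$\tau_{p_c-\varepsilon}(x)\le C\langle x\rangle^{2-d}e^{-c\sqrt\varepsilon\,|x|}.\tag{3}$$
Estimates (1) and (2) follow from the triangle condition; see [BA, Hu1]. Estimate (3) is [HMS, Theorem 1.1].

A *ghost set* $\mathcal G$ of intensity $h\in(0,1]$ contains each vertex with probability $h$, independently of everything else. Put $M(p,h)=\mathbb P(K_p\cap\mathcal G\ne\emptyset)$. By (1) and (2),
$$M(p_c,h)\asymp\sqrt h,\qquad M(p_c+\varepsilon,h)\le C(\sqrt h+\varepsilon).\tag{4}$$

Let $V_s=\{v:|K_{p_c}(v)|\ge s\}$. The next lemma is a variant of a bound of Aizenman [Ai].

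**Lemma 1.** For $r,s\ge1$ and integers $k\ge1$,
$$\sum_{v_1,\dots,v_k\in B_r}\mathbb P(v_1,\dots,v_k\text{ lie in one critical cluster of size}\ge s)\le C_ks^{-1/2}r^{d+4(k-1)},\tag{5}$$
$$\mathbb E|V_s\cap B_r|^k\le C_k(r^4+s^{-1/2}r^d)^k.\tag{6}$$

*Proof.* Let $f(z)=\min(1,r/\langle z\rangle)^{d+2}$. Then $\mathbf 1_{B_r}\le f$ and $\sum f\le Cr^d$. Splitting the convolution at distance $\max(r,|z|/2)$ from $z$ gives
$$\tau*f(z)\le Cr^2\min(1,r/\langle z\rangle)^{d-2}.$$
Since $2(d-2)\ge d+2$, we obtain $(\tau*f)^2\le Cr^4f$.

At the cost of a constant factor, replace the size condition in (5) by the condition that the cluster meets a ghost set of intensity $1/s$. The tree-graph decomposition and BK bound the result by a sum over rooted binary trees with leaves $v_1,\dots,v_k$. Each tree edge contributes a factor $\tau$, and the root contributes $M(p_c,1/s)$.

Sum over positions, starting at the leaves. By induction, a subtree with $j$ leaves and root position $z$ contributes at most $C_jr^{4(j-1)}f(z)$. Summing over the position of the root proves (5).

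For (6), partition $v_1,\dots,v_k$ according to their clusters. Apply BK to the different clusters, and (5) to each. ∎

### The invasion

The edges $e_n$ form a tree rooted at $x_1$. The words *parent* and *ancestor* refer to this tree. It is contained in the minimal spanning forest, and
$$y\in\mathcal T(x)\iff I(x)\cap I(y)\ne\emptyset\tag{7}$$
by [LPS, Propositions 3.3 and 3.4]. (The free and wired forests coincide on $\mathbb Z^d$.)

We use three elementary facts.

**Fresh labels.** Let $\mathcal F_n$ record the labels of the edges meeting $I_{n-1}$, where $I_0=\emptyset$ and $\mathcal F_0$ is trivial. These labels determine $x_1,\dots,x_n$. Given $\mathcal F_n$, all other labels are independent and uniform. The same holds at stopping times, and for two invasions given $\mathcal F^x_m\vee\mathcal F^y_n$. Listed in order of inspection, the labels are i.i.d., and the first $Dn$ of them determine $e_1,\dots,e_n$ and $u_1,\dots,u_n$.

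**Closed sets.** We have $u_n>p$ if and only if $I_n$ is a union of $p$-clusters. Critical clusters are finite, so the invasion exhausts each critical cluster it enters before it enters another.

**Restarting.** Let $T_p=\min\{n:|K_p(x_n)|=\infty\}$. Then $T_p\le n$ if and only if $u_m\le p$ for all $m\ge n$. If $1<T_p<\infty$, then $u_{T_p-1}>p$, so every edge leaving $I_{T_p-1}$ has label above $p$. Hence, from time $T_p$ on, the invasion coincides with the invasion started at $x_{T_p}$.

## 3. Sparse sets are rarely closed

For finite $A$, put $\phi_A(z)=\sum_{a\in A}\tau(z-a)$. For $\kappa\ge1$, call a finite set $S$ *$\kappa$-sparse* if it has a subset $A$ with
$$|A|\ge|S|/16\qquad\text{and}\qquad\sup_z\phi_A(z)\le\kappa.$$
Up to a constant factor, it suffices to bound $\phi_A$ on $A$. Indeed, if $a\in A$ is nearest to $z$, then $|a-b|\le2|z-b|$ for all $b\in A$, so $\phi_A(z)\le C\phi_A(a)$.

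Take a ghost set of intensity $h$. Let $\mathcal C^S$ be the set of vertices outside $S$ joined to $\mathcal G\setminus S$ by a $p_c$-open path avoiding $S$. A *contact* is a vertex of $S$ adjacent to $\mathcal C^S$. Let $Y(S)$ be the number of contacts.

**Lemma 2.** There is $c_0>0$ with the following property. If $S$ is a deterministic $\kappa$-sparse set of size $m$, and $\kappa m^{-3/5}\le c_0\sqrt h$ and $\kappa\sqrt h\le c_0$, then
$$\mathbb P\big(Y(S)\ge c_0m\sqrt h/\kappa\big)\ge\tfrac12.$$

*Proof.* Let $A$ witness sparsity. Let $X$ count the vertices of $A$ whose critical cluster in the whole lattice meets $\mathcal G$. Put $M=M(p_c,h)$, so that $\mu:=\mathbb EX=M|A|\ge cm\sqrt h$.

The tree-graph bound gives
$$\operatorname{Var}X\le M\sum_{a,b\in A}\tau*\tau(a-b).$$
Let $r=m^{1/5}$. Since $\tau*\tau(x)\le C\langle x\rangle^{4-d}$, this convolution is at most $Cr^2\tau(x)$ for $|x|\le r$, and at most $Cr^{-3}$ otherwise. Thus $\operatorname{Var}X\le C\mu\kappa m^{2/5}$. For small $c_0$, Chebyshev's inequality gives $\mathbb P(X\le\mu/2)\le1/4$.

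Now reveal $\mathcal C^S$ by exploring from $\mathcal G\setminus S$ in the complement of $S$. The edges not meeting $\mathcal C^S$, and the set $\mathcal G\cap S$, keep their original independent laws.

Suppose $a$ is counted by $X$. Follow an open path from $a$ to $\mathcal G$ until it first meets $\mathcal C^S\cup(\mathcal G\cap S)$. An open path can enter $\mathcal C^S$ only from $S$. So $a$ is joined, by an open path avoiding $\mathcal C^S$, to a contact or to a vertex of $\mathcal G\cap S$. Therefore
$$\mathbb E[X\mid\mathcal C^S]\le\kappa\,(Y(S)+hm).$$
On the event $Y(S)<c_0m\sqrt h/\kappa$, the right side is at most $2c_0m\sqrt h$, which is at most $\mu/8$ for small $c_0$. By Markov's inequality, the intersection of this event with $\{X>\mu/2\}$ has probability at most $1/4$. Adding the two bounds proves the lemma. ∎

Fix $p=p_c+\varepsilon\in(p_c,1)$. Let $\mathcal C$ be a union of critical clusters, determined by the critical configuration and $\mathcal G$.

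Call step $j$ of the invasion a *trial* if $I_j\cap\mathcal C=\emptyset$ and $x_j$ is adjacent to $\mathcal C$. Choose an edge from $x_j$ to $\mathcal C$ by a fixed rule. The trial *succeeds* if this edge is $p$-open. It is *internal* if $u_1,\dots,u_{j-1}\le p$.

Let $F_t$ be the event that there are at least $\lceil t\rceil$ trials and the first $\lceil t\rceil$ of them fail. Define $F'_t$ in the same way using internal trials.

**Lemma 3.** For $t>0$,
$$\mathbb P(F_t)\le e^{-\varepsilon t},\qquad \mathbb P(F'_t)\le\frac{\mathbb P(K_p\cap\mathcal C\ne\emptyset)}{e^{\varepsilon t}-1}.$$

*Proof.* We may take $t$ to be an integer. Condition on $\mathcal G$ and on which edges are $p_c$-open. The edge chosen at a trial $j$ is $p_c$-closed and does not meet $I_{j-1}$. Given the past, the trial therefore succeeds with probability $\varepsilon'=\varepsilon/(1-p_c)\geq\varepsilon$. This proves the first bound.

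The first successful internal trial is the $i$-th one with probability $\mathbb P(F'_i)\,\varepsilon'/(1-\varepsilon')$. These events are disjoint, and each implies that $K_p$ meets $\mathcal C$. Also $\mathbb P(F'_t)\le(1-\varepsilon')^{t-i}\mathbb P(F'_i)$ for $i\le t$. Summing over $i\le t$ gives
$$\mathbb P(K_p\cap\mathcal C\ne\emptyset)\ge\mathbb P(F'_t)\big((1-\varepsilon')^{-t}-1\big).\qquad∎$$

**Proposition 4.** Suppose $h\le1/2$, $\kappa n^{-3/5}\le c_0\sqrt h$ and $\kappa\sqrt h\le c_0$. Put $t=c_0n\sqrt h/\kappa$. Then
$$\mathbb P\big(\exists m\in[n,2n):u_m>p\text{ and }I_m\text{ is }\kappa\text{-sparse}\big)\le2e^{4hn-\varepsilon t},\tag{8}$$
$$\mathbb P\big(n\le|K_p|<2n\text{ and }K_p\text{ is }\kappa\text{-sparse}\big)\le\frac{2e^{4hn}M(p,h)}{e^{\varepsilon t}-1}.\tag{9}$$

*Proof.* Let $\mathcal C$ be the union of the critical clusters meeting $\mathcal G$. Partition the event in (8) into events $E_S$, according to the value $S$ of $I_m$ for the first admissible $m$.

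The event $E_S$ depends only on labels of edges meeting $S$. Hence the events
$$E_S,\qquad\{\mathcal G\cap S=\emptyset\},\qquad\{Y(S)\ge t\}$$
are independent. The second has probability at least $e^{-4hn}$. The third has probability at least $1/2$ by Lemma 2.

If all three occur, then $S$ is a union of $p$-clusters and is disjoint from $\mathcal C$. Every contact gives a trial, and all trials up to step $|S|$ fail. So $F_t$ occurs. Summing over $S$ and applying Lemma 3 proves (8).

For (9), use $E_S=\{K_p=S\}$. The trials up to step $|S|$ are then internal. ∎

## 4. The invasion approaches criticality

Fix $\delta\in(0,1/20]$. For dyadic $n$, put
$$q_n=p_c+n^{-1/2+\delta},\qquad Q_n=\{u_m\le q_n\text{ for all }n\le m<2n\}.$$

**Lemma 5.** Fix $\eta\in(0,1/40]$. Let $n$ be dyadic, $s=n^{1-3\delta}$ and $A_n=I_n\cap V_s$. W.o.p., if $Q_{n/2}$ occurs, then $|A_n|\ge n/4$ and
$$\sum_{a\in A_n:\,|a-z|\ge R}\tau(z-a)\le C(1+n^\eta/R)\qquad\text{for all }z\in I_n,\ R\ge1.\tag{10}$$

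*Proof.* Let $\sigma_1<\sigma_2<\cdots$ be the times $m$ at which $p_c<u_m\le q_{n/2}$. W.o.p., at most $J=\lceil4Dn^{1/2+\delta}\rceil$ of the first $Dn$ inspected labels lie in this interval. In that case at most $J$ of the $\sigma_j$ are less than $n$.

Put $\xi_j=\min(s,|K_{p_c}(x_{\sigma_j+1})|)$, with $\xi_j=0$ if $\sigma_j$ does not exist. This cluster avoids $I_{\sigma_j}$, so it uses fresh labels. By (1),
$$\mathbb E[\xi_j\mid\mathcal F_{\sigma_j+1}]\le C\sqrt s.$$
The cluster is exhausted by time $\sigma_{j+1}$, so $\xi_j$ is $\mathcal F_{\sigma_{j+1}+1}$-measurable. Using $e^x\le1+2x$ on $[0,1]$, we obtain
$$\mathbb P\Big(\sum_{j\le J}\xi_j\ge\frac n8\Big)\le\exp\Big(\frac{CJ}{\sqrt s}-\frac n{8s}\Big)\le\exp\Big(Cn^{5\delta/2}-\frac{n^{3\delta}}8\Big).$$
This is negligible.

On $Q_{n/2}$, each vertex of $I_n\setminus I_{n/2}$ lies in $K_{p_c}(x_{n/2})$ or in a cluster $K_{p_c}(x_{\sigma_j+1})$ with $\sigma_j<n$. Outside the exceptional events above, at most $s+n/8\le n/4$ of these vertices lie outside $V_s$. Thus $|A_n|\ge n/4$.

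By (6) and Markov's inequality, w.o.p.
$$|V_s\cap B_r(z)|\le n^\eta(r^4+s^{-1/2}r^d)$$
for all $z\in B_{\rho n}$ and all dyadic $r\le2n^{1/5}$. The vertices of $A_n$ farther than $n^{1/5}$ from $z$ contribute at most $Cn\cdot n^{(2-d)/5}\le C$ to (10). The others contribute at most
$$Cn^\eta\sum_{\substack{r\text{ dyadic}\\R\le r\le2n^{1/5}}}\big(r^{6-d}+s^{-1/2}r^2\big)\le Cn^\eta\big(R^{-1}+n^{-1/40}\big).\qquad∎$$

**Lemma 6 (induction step).** For dyadic $n$, the probability of $Q_{n/2}\setminus Q_n$ is negligible.

*Proof.* Apply Lemma 5 with $\eta=\delta/2$ and $R=1$. W.o.p., on $Q_{n/2}$, every $I_m$ with $n\le m<2n$ is $\kappa$-sparse with $\kappa=Cn^{\delta/2}$. Now apply (8) with $p=q_n$ and $h=1/n$. Its hypotheses hold for large $n$, and $\varepsilon t\ge cn^{\delta/2}$. ∎

**Lemma 7 (starting the induction).** Let $k$ be the largest dyadic number not exceeding $n^{1/(8d)}$. W.o.p., some $v\in I_n$ has $|K_{q_k}(v)|\ge2k$.

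*Proof.* Fix a set $S$ of size $n$. Let $Z(S)$ count the vertices outside $S$, adjacent to $S$, whose critical cluster in the complement of $S$ has at least $2k$ vertices.

For any finite nonempty $F$, the difference set $S-F$ has at least $n$ points. By isoperimetry, its outer vertex boundary has at least $c\sqrt n$ points. For each such boundary point $z$, the translate $F+z$ is disjoint from $S$ and adjacent to it.

Sum over one representative $F$ of each translation class with $2k\le|F|\le bk$. If the constant $b$ is large, (1) gives
$$\sum_F\mathbb P(F\text{ is a critical cluster})=\mathbb E\big[|K_{p_c}|^{-1};\,2k\le|K_{p_c}|\le bk\big]\ge ck^{-3/2}.$$
Distinct clusters of this size that are disjoint from $S$ and adjacent to it contribute distinct vertices to $Z(S)$. Hence $\mathbb EZ(S)\ge c\sqrt n\,k^{-3/2}$.

Whether $v$ is counted by $Z(S)$ depends only on edges inside $B_{2\rho k}(v)$. Split $\mathbb Z^d$ into residue classes modulo $4\rho k+1$. Within each class the indicators are independent, and some class has total mean at least $c\sqrt n\,k^{-d-3/2}\ge cn^{1/4}$. By Chernoff's bound, $Z(S)\ge cn^{1/4}$ w.o.p., uniformly in $S$.

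The variable $Z(S)$ is independent of the event $\{I_n=S\}$. So w.o.p. at least $cn^{1/4}$ vertices of $I_n$ are adjacent to $V_{2k}$.

Take $\mathcal C=V_{2k}$ and $p=q_k$ in Lemma 3. If the conclusion of the present lemma fails, then all these vertices give trials, and all trials up to step $n$ fail. Since $q_k-p_c\ge n^{-1/8}$, this has negligible probability. ∎

**Proof of Theorem C(1).** Take $k$ as in Lemma 7. If $|K_{q_k}(v)|\ge2k$, the invasion from $v$ satisfies $Q_k$. By Lemma 6 and a union bound, w.o.p. every such $v\in B_{\rho n}$ satisfies $Q_{2^jk}$ for all $j\ge0$. In particular, its $q_k$-cluster is infinite.

Together with Lemma 7, this gives $T:=T_{q_k}\le n$ w.o.p. The preceding paragraph then applies to $v=x_T$. By restarting, for every $m\ge2n$,
$$u_m\le p_c+\Big(\frac{m-T+1}2\Big)^{-1/2+\delta}\le p_c+2m^{-1/2+\delta}.$$
Since $\delta$ can be arbitrarily small, the assertion follows. ∎

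**Proof of Theorem C(2).** For dyadic $m$, let $E_m$ be the event that the $q_m$-open edges among $e_1,\dots,e_{2m-1}$ contain a path whose endpoints are at distance at least $m^{1/4+3\delta}$. This event depends on the first $2Dm$ inspected labels.

Put $p'=p_c-m^{-1/2}$. Under a new law $\mathbb P'$, let the labels be i.i.d. with density $p'/q_m$ on $[0,q_m]$ and $(1-p')/(1-q_m)$ on $(q_m,1]$. The $q_m$-open edges then form Bernoulli$(p')$ percolation. By (3) and a union bound over the endpoints,
$$\mathbb P'(E_m)\le Cm^{2d}e^{-cm^{3\delta}}.$$
Applying Cauchy–Schwarz to the likelihood ratio of the first $2Dm$ labels gives
$$\mathbb P(E_m)^2\le\mathbb P'(E_m)\Big(1+\frac{(q_m-p')^2}{p'(1-p')}\Big)^{2Dm}\le\mathbb P'(E_m)\,e^{Cm^{2\delta}}.$$
So $\mathbb P(E_m)$ is negligible.

On $Q_m\setminus E_m$, every vertex of $I_{2m}$ is within distance $m^{1/4+3\delta}$ of $I_m$. By part (1), w.o.p. this holds for all dyadic $m\ge n^{1/4}$. Summing over scales gives $I_n\subset B_{Cn^{1/4+3\delta}}$, and $\delta$ is arbitrary. ∎

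**Proof of Theorem C(3).** Part (1) and Borel–Cantelli give the upper bound.

For the lower bound, count labels as in Lemma 5 on each dyadic scale between $\sqrt n$ and $n$. With part (1), this shows that w.o.p. at most $Cn^{1/2+\delta}$ times $m<n$ have $u_m>p_c$.

Let $p=p_c+n^{-1/2-2\delta}$. If $T_p=m+1>1$, then $u_m>p_c$, and $x_{m+1}$ has an infinite $p$-open path avoiding $I_m$. At each time $m$ with $u_m>p_c$, such a path has conditional probability at most $\theta(p)$. By (2), $\mathbb P(T_p\le n)\le Cn^{-\delta}$. Borel–Cantelli along dyadic $n$, and monotonicity of $\sup_{m\ge n}u_m$, finish the proof. ∎

## 5. Finite supercritical clusters

Here we take $\delta=1/20$. We first improve the sparsity parameter to a constant, following the local regularity argument of [KN].

**Lemma 8.** There is a constant $\kappa$ with the following property. Let $n$ be dyadic and $p=p_c+\varepsilon$ with $0<\varepsilon\le n^{-9/20}$. W.o.p., uniformly in $\varepsilon$, if $n\le|K_p|<2n$, then $K_p$ is $\kappa$-sparse.

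*Proof.* Let $\eta=1/(10d^2)$. Consider dyadic $r\in[r_0,2n^\eta]$, where $r_0$ is a large dyadic constant, and put $\ell=r^{3d}$.

Call $v$ *$r$-bad* if the $p$-configuration restricted to $B_\ell(v)$ has either

- a cluster with more than $r^{17/4}$ vertices in $B_r(v)$, or
- more than $r^{1/4}$ clusters meeting both $B_r(v)$ and $B_\ell(v)\setminus B_{\ell-\rho}(v)$.

If $v$ is not $r$-bad, every $p$-cluster of the whole lattice has at most $r^{9/2}$ vertices in $B_r(v)$.

At $p_c$, the first alternative has probability negligible in $r$, by (5) with $s=1$. By (1), a single crossing as in the second alternative has probability at most $Cr^d\ell^{-1/2}\le1/2$. BK therefore bounds the second alternative by $2^{-r^{1/4}}$.

The box contains at most $Cn^{3/10}\le C/\varepsilon$ edges. Passing from $p_c$ to $p$ thus multiplies probabilities by at most $(p/p_c)^{C/\varepsilon}\le C$. Hence $\beta_r:=\mathbb P(v\text{ is }r\text{-bad})$ is negligible in $r$, uniformly in $n$ and $\varepsilon$.

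Fix $r$ and a residue class modulo $2\ell+1$. The boxes $B_\ell(v)$ with $v$ in this class are disjoint. Reveal all labels inside such a box when the invasion first enters it. These labels are fresh, so the successive centres are $r$-bad independently with probability $\beta_r$.

At most $n$ boxes are entered by time $n$. By Hoeffding's inequality, w.o.p. $I_n$ contains at most $n\beta_r+n^{2/3}$ vertices of this class that are $r$-bad. Summing over classes and scales, the number of vertices of $I_n$ that are bad at some scale is w.o.p. at most
$$Cn\sum_{r}r^{3d^2}\beta_r+Cn^{29/30}\log n\le n/8,$$
provided $r_0$ and $n$ are large.

Suppose now that $n\le|K_p|<2n$. Then $I_n\subset K_p$ and $Q_{n/2}$ occurs. Remove the bad vertices from the set $A_n$ of Lemma 5, and call the result $A$. Outside an event of negligible probability, $|A|\ge n/8\ge|K_p|/16$. For $z\in A$, using (10) with $R=n^\eta$ for the distant vertices, we get
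$$\phi_A(z)\le|B_{r_0}|+C\sum_{r\text{ dyadic}}r^{9/2}r^{2-d}+C.$$
The sum converges because $d\ge7$. ∎

**Proof of Theorem B.** By summing over scales, it suffices to prove the tail bound for $\mathbb P(n\le|K_p|<2n)$ with $n$ large and dyadic. There are three cases.

If $\varepsilon\le n^{-1/2}$, use (2).

If $\varepsilon\ge n^{-9/20}$, note that $|K_p|=m<\infty$ implies $u_m>p$. The probability is then negligible by Theorem C(1).

In the remaining case, put $\lambda=\varepsilon^2n\ge1$. Take $\kappa$ from Lemma 8, and set $a=c_0/(8\kappa)$ and $h=a^2\varepsilon^2$. The hypotheses of Proposition 4 hold for large $n$, and $\varepsilon t=8a^2\lambda$. By (4), (9) and Lemma 8, the probability is at most a negligible term plus
$$\frac{C\varepsilon\,e^{4a^2\lambda}}{e^{8a^2\lambda}-1}\le Cn^{-1/2}\sqrt\lambda\,e^{-4a^2\lambda}\le Cn^{-1/2}e^{-c\lambda}.$$
This proves the tail bound. Multiplying it by $n^{k-1}$ and summing, with the error term taken of order $n^{-k-1}$, gives the upper bound on the $k$-th moment.

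For the lower bound, (1) and (2) give
$$\mathbb P(n\le|K_p|<\infty)\ge cn^{-1/2}-C\varepsilon.$$
The right side is at least $\varepsilon$ for $n=\lfloor c'\varepsilon^{-2}\rfloor$ with $c'$ small. So the $k$-th truncated moment is at least $c_k\varepsilon^{1-2k}$. ∎

## 6. The probability that two invasions merge

For a large integer $L$, put $p_L=p_c+1/L$. Let $H_L(v)$ be the set of vertices joined to $v$ by a $p_L$-open path of length at most $L$.

**Lemma 9.** Let $\delta>0$.

(a) W.o.p. in $L$, we have $|H_L(0)|\le L^{2+\delta}$ and $H_L(0)\subset B_{L^{1/2+\delta}}$.

(b) Uniformly in $z$, the probability that a $p_L$-open self-avoiding path of length in $[L/2,L]$ joins $0$ to $z$ is at most $CL^{1-d/2+\delta}$.

*Proof.* Let $p'<p$, and consider any family of paths of length at most $L$. Choosing one $p$-open path as a function of the $p$-configuration shows that
$$\mathbb P(\text{some path is }p\text{-open})\le(p/p')^L\,\mathbb P(\text{some path is }p'\text{-open}).\tag{11}$$

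(a) By (11), $\mathbb P(v\in H_L(0))\le C\tau_{p_c-1/L}(v)$. With (3), this gives the containment and the bound $\mathbb E|H_L(0)|\le CL$.

Apply the tree-graph decomposition inside a breadth-first spanning tree of $H_L(0)$. For $k$ target vertices it produces $2k-1$ edge-disjoint paths, each of length at most $L$. By BK, $\mathbb E|H_L(0)|^k\le C_kL^{2k-1}$. Markov's inequality gives the volume bound.

(b) By (11), we may work at $p_c$. Let $r=L^{1/2-\eta}$ with $\eta>0$ small, and let $\Lambda=B_r(0)\cup B_r(z)$. The path has at least $L/4$ vertices in $\Lambda$, or at least $L/4$ outside it.

In the first case, there are at least $\binom{\lceil L/4\rceil}k$ tuples $(v_1,\dots,v_k)\in\Lambda^k$ with disjoint connections from $0$ to $v_1$, from $v_1$ to $v_2$, and so on. By BK, the expected number of such tuples is at most $(Cr^2)^k$. So this case has probability at most $C_kL^{-2\eta k}$ for every $k$.

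By BK, Markov's inequality and Cauchy–Schwarz, the second case has probability at most
$$\frac4L\sum_{v\notin\Lambda}\tau(v)\tau(z-v)\le\frac{Cr^{4-d}}L.$$
Take $\eta\le\delta/(d-4)$. ∎

Fix $\delta\in(0,1/20]$ and vertices $x,y$ with $R=|x-y|$ large. Put
$$N_L=\lceil L^{2+\delta}\rceil,\qquad\varepsilon_n=R^\delta n^{-1/2+\delta}.$$
Let $L_0$ be the largest dyadic number with $L_0^{1/2+\delta}\le R/3$. Below, $L$ ranges over dyadic numbers at least $L_0$.

Let $\mathcal E(x)$ be the event that the invasion from $x$ satisfies $u_n\le p_c+\varepsilon_n$ for all $n$ and that, for every $L$, writing $T=T_{p_L}$,
$$T\le N_L,\qquad|H_L(x_T)|\le N_L,\qquad I_{N_L}\cup H_L(x_T)\subset B_{L^{1/2+\delta}}(x).$$
This event holds w.o.p. in $R$. To see this, apply Theorem C and Lemma 9(a) with a smaller exponent, and take a union bound over the possible values of $x_T\in B_{\rho N_L}(x)$. The condition on $u_n$ is automatic for $n\le R^\delta$.

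We make three definitions for either invasion. Each is decided by $\mathcal F_n$.

- The vertex $x_n$ is *$L$-deep* if $n>N_L$, its ancestral path has at least $L$ edges, and the last $L$ of them are $p_L$-open.
- It is *$L$-early* if it is among the first $2N_{2L}$ invaded vertices that are not $2L$-deep.
- It is *$L$-marked* if it is $L$-deep, and it and all its ancestors are $L$-early.

On $\mathcal E(x)$, every vertex invaded after time $N_L$ descends from $x_T$ through $p_L$-open edges. Hence the vertices that are not $L$-deep lie in $I_{N_L}\cup H_L(x_T)$, and there are at most $2N_L$ of them. Also, children of $L$-deep vertices are $L$-deep. We therefore have, on $\mathcal E(x)$:

**(P1)** Every invaded vertex outside $B_{R/3}(x)$ is $L_0$-deep.

**(P2)** Every invaded vertex that is not $2L$-deep is $L$-early. If it is also $L$-deep, it is $L$-marked.

The next lemma says that a marked vertex is unlikely to occupy a prescribed position, even after conditioning on the other invasion.

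**Lemma 10.** For $n\ge0$ and every $\mathcal F^y_n$-measurable vertex $z$,
$$\mathbb P\big(\exists m:\ x_m=z\text{ is }L\text{-marked and }I_m(x)\cap I_n(y)=\emptyset\ \big|\ \mathcal F^y_n\big)\le\alpha_L:=CL^{2-d/2+2\delta}.$$

*Proof.* On this event, $z$ has at least $L/2$ ancestors $x_i$ at tree distance in $[L/2,L]$, and all of them are $L$-early. The tree path from such an $x_i$ to $z$ is $p_L$-open and avoids $I_{i-1}(x)\cup I_n(y)$.

Given $\mathcal F^x_i\vee\mathcal F^y_n$, the edges available to such a path have fresh labels. By Lemma 9(b), such a path exists with conditional probability at most $CL^{1-d/2+\delta}$.

There are never more than $2N_{2L}$ vertices that are $L$-early. Summing over $i$, the required probability is at most $(2/L)\cdot2N_{2L}\cdot CL^{1-d/2+\delta}$. ∎

**The bound for $I(x)$.** Suppose $\mathcal E(x)$ occurs and $y\in I(x)$. By (P1), there is a largest $L$ for which $y$ is $L$-deep in the invasion from $x$. By (P2), it is $L$-marked. Lemma 10 with $n=0$ gives
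$$\mathbb P\big(y\in I(x),\,\mathcal E(x)\big)\le\sum_L\alpha_L\le CL_0^{2-d/2+2\delta}.\tag{12}$$
Since $L_0\asymp R^{2/(1+2\delta)}$ and $\delta$ is arbitrary, this proves the second inequality of Theorem A.

**The bound for $\mathcal T(x)$.** Suppose that $\mathcal E(x)\cap\mathcal E(y)$ occurs and $y\in\mathcal T(x)\setminus I(x)$. By (7), the invasion from $y$ enters $I(x)$. Let $x_m$ be the first vertex of $I(x)$ it reaches, and let $y_n$ be the parent of this vertex in the invasion from $y$. Then
$$I_m(x)\cap I_n(y)=\emptyset,\qquad x_m\text{ is adjacent to }y_n,\tag{13}$$
and
$$p_c<U_{\{x_m,y_n\}}\le p_c+\varepsilon_n.\tag{14}$$
The lower bound in (14) holds because $I(x)$ is a union of critical clusters and does not contain $y_n$. The upper bound holds because the invasion from $y$ takes this edge at some step $k\ge n$, and $\varepsilon_k\le\varepsilon_n$.

By (P1), at least one of $x_m,y_n$ is $L_0$-deep in its own invasion. Take the largest $L$ for which at least one is $L$-deep. By (P2), both are $L$-early and at least one is $L$-marked.

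Let $A^L_{m,n}$ be the event that (13) holds, both vertices are $L$-early, and at least one is $L$-marked. This event belongs to $\mathcal F^x_m\vee\mathcal F^y_n$. On it, the edge $\{x_m,y_n\}$ meets neither $I_{m-1}(x)$ nor $I_{n-1}(y)$, so (14) has conditional probability at most $\varepsilon_n$. Thus
$$\mathbb P\big(y\in\mathcal T(x)\setminus I(x),\,\mathcal E(x),\,\mathcal E(y)\big)\le\sum_L\sum_{m,n}\varepsilon_n\,\mathbb P(A^L_{m,n}).\tag{15}$$

Fix $L$, and first consider the contribution in which $x_m$ is marked. Condition on $\mathcal F^y_n$ and apply Lemma 10 to the $D$ neighbours of $y_n$. The contribution is at most
$$D\alpha_L\,\mathbb E\sum_n\varepsilon_n\mathbf 1\{y_n\text{ is }L\text{-early}\}\le D\alpha_L\sum_{j\le2N_{2L}}\varepsilon_j\le C\alpha_LR^\delta L^{1+3\delta}.$$

If instead $y_n$ is marked, then $n>N_L$. Apply Lemma 10 with the two invasions exchanged. This contribution is at most
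$$\varepsilon_{N_L}\cdot2N_{2L}\cdot D\alpha_L\le C\alpha_LR^\delta L^{1+3\delta}.$$

So (15) is at most
$$CR^\delta\sum_{L\ge L_0}L^{3-d/2+5\delta}\le CR^\delta L_0^{3-d/2+5\delta},$$
where the dyadic sum converges because $d\ge7$. Adding (12) and the negligible failure probabilities gives
$$\mathbb P(y\in\mathcal T(x))\le CR^{6-d+O(\delta)}.$$
This proves the third inequality of Theorem A.

## 7. Completion of the proof of Theorem A

By translation invariance and countability, it suffices to treat $x=0$.

**The path to infinity.** The invasion tree is an infinite subtree of the one-ended tree $\mathcal T(0)$, so it contains $\Gamma(0)$. Let $p=p_c+R^{-2+\delta}$. By Theorem C, w.o.p. in $R$,
$$u_m\le p\ \text{ whenever }\ I_m\not\subset B_{R/2}.\tag{16}$$

Let $|z|=R$. If (16) holds and $z=x_m\in\Gamma(0)$, then the rest of $\Gamma(0)$ is an infinite $p$-open path from $z$ avoiding $I_{m-1}$. Given $\mathcal F_m$, such a path has probability at most $\theta(p)\le CR^{-2+\delta}$. Summing over $m$, up to a negligible error,
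$$\mathbb P(z\in\Gamma(0))\le CR^{-2+\delta}\,\mathbb P(z\in I(0)).$$
This proves the first inequality of Theorem A.

**Upper bounds on the three volumes.** Sum the three inequalities over $B_R$. Markov's inequality, Borel–Cantelli along dyadic $R$, and monotonicity give the almost sure upper bounds.

**Lower bounds for $I(0)$ and $\Gamma(0)$.** The lower bound for $I(0)$ follows directly from Theorem C(2).

For $\Gamma(0)$, put $L=\lfloor R^{2-\delta}\rfloor$. On (16), the path is $p_L$-open from its first vertex outside $B_{R/2}$ onward. By Lemma 9(a), w.o.p. $H_L(v)\subset B_{R/4}(v)$ for all $v\in B_R$. The next $L$ vertices of the path then lie in $B_R$, and Borel–Cantelli gives the lower bound.

**The number of trees.** Choose dyadic $n\asymp R^{4-\delta}$ and put $s=n^{1-3\delta}$. By Theorem C and Lemma 5, w.o.p. every $v\in B_R$ satisfies
$$I_n(v)\subset B_{2R},\qquad|I_n(v)\cap V_s|\ge n/4.$$
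Every tree meeting $B_R$ then contains at least $n/4$ vertices of $V_s\cap B_{2R}$. By (1),
$$\mathbb E\mathcal N_R\le CR^ds^{-1/2}n^{-1}+o(1)\le CR^{d-6+O(\delta)}.\tag{17}$$

Conversely, let $P_R$ count the ordered pairs of vertices of $B_R$ that lie in the same tree. Cauchy–Schwarz gives $\mathcal N_R\ge|B_R|^2/P_R$, and Section 6 gives $\mathbb EP_R\le CR^{d+6+\delta}$. Markov's inequality and Borel–Cantelli along dyadic $R$ now give $\mathcal N_R=R^{d-6+o(1)}$ almost surely.

**The lower bound for $\mathcal T(0)$.** We have
$$\mathcal N_R=\sum_{v\in B_R}\frac1{|\mathcal T(v)\cap B_R|}\ge\sum_{v\in B_R}\frac1{|\mathcal T(v)\cap B_{2R}(v)|}.$$
Taking expectations and using (17),
$$\mathbb E\big[|\mathcal T(0)\cap B_{2R}|^{-1}\big]\le CR^{-6+O(\delta)}.$$
Markov's inequality and Borel–Cantelli along dyadic $R$ give $|\mathcal T(0)\cap B_R|\ge R^{6-o(1)}$ almost surely. ∎
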